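\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newcommand{\df}{\operatorname{def}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\Rmax}{R_{\max}}
\newcommand{\Rmin}{R_{\min}}
\newcommand{\X}{\mathcal X}

\title{Scans of Data and Number of Queries: Near-Optimal Quantum Maximum Matching in the Adjacency List Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we ask how often an exact matching algorithm must return to the adjacency lists of its input. The question is central to quantum query algorithms, which can search a list quickly but do not learn the entries they pass over. For a graph with $n$ vertices and $m\ge n$ edges, the best known algorithms for maximum matching make $O(n^{3/4}\sqrt m)$ quantum queries to the lists, even when the graph is bipartite.

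We show that the correct bound is $\sqrt{mn}$, up to polylogarithmic factors, for bipartite and nonbipartite graphs alike. The upper bound comes from a deterministic algorithm that scans each list polylogarithmically many times on average and keeps $\tO(n)$ edges. It resembles the dual-primal method of Ahn and Guha, in which one access to the data is reused over many iterations. We add a convex penalty to the dual of matching, under which all the scans that go out of date can be charged to the increase of a single bounded potential.
\end{abstract}

\section{Introduction}

An algorithm that cannot afford to copy its input has to decide when to look at it again. Consider quantum algorithms in the \emph{adjacency list model}. The degrees of a simple graph $G=(V,E)$ are given, and a query $(v,i)$ returns the $i$th neighbor of $v$, in an arbitrary fixed order. Queries may be made in superposition, and only queries are charged. D\"urr et al.~\cite{DHHM} showed that minimum spanning trees, strong connectivity and shortest paths have query complexity $\sqrt{mn}$, up to logarithmic factors. Maximum matching has resisted such a bound. The best known is $O(n^{3/4}\sqrt{m+n})$, due to Beigi and Taghavi~\cite{BT} for bipartite graphs and to Kimmel and Witter~\cite{KW} in general. Both algorithms run $\sqrt n$ phases of augmenting paths, and each phase returns to all the lists. Can a maximum matching be found at the price of a spanning tree?

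The question has a classical core. A \emph{test} $(v,i,S)$ asks whether the $i$th neighbor of $v$ belongs to the set $S\subseteq V$. If the answer is positive the algorithm also learns the neighbor, and otherwise it learns nothing more. By a theorem of Lin and Lin~\cite{LL}, an algorithm with $T$ tests, of which $P$ are positive, yields a quantum algorithm with $\tO(\sqrt{TP})$ queries. So we would like $\tO(m)$ tests with $\tO(n)$ positive answers.

It is natural to iterate on the dual, where each edge is a constraint, and to test for violated constraints. Two obstacles appear. The dual of nonbipartite matching has a variable for every odd set, so cutting plane methods run in exponential dimension. And even for bipartite graphs, where $\tO(n)$ iterations suffice~\cite{BBEMN}, the dual solution changes in every iteration. A negative test does not identify the entry, so the entry seems to need a new test each time, for a total of $\tO(mn)$ tests.

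\medskip\noindent{\bf Our Results:} We determine the quantum query complexity up to polylogarithmic factors.

\begin{theorem}\label{thm:quantum}
A maximum matching of any graph can be found, with bounded error, using $O(\sqrt{n(m+n)}\,\log^{11}n)$ quantum queries in the adjacency list model. For $n\le m\le n^2$, computing just the size of a maximum matching in bipartite graphs with at most $n$ vertices and $m$ edges requires $\Omega(\sqrt{mn})$ queries.
\end{theorem}

\begin{theorem}\label{thm:tests}
There is a deterministic algorithm that finds a maximum matching of any graph using $O((m+n)\log^{11}n)$ tests, of which $O(n\log^{10}n)$ are positive.
\end{theorem}

These are bounds on access to the input. We make no claim about running time, and we have not tried to optimize the logarithms. Algorithm~\ref{alg:outline} gives the outline.

\begin{algorithm}[h]
{\small
\begin{algorithmic}[1]
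\STATE Keep a subgraph $H$ of the edges found so far, and a penalized optimal dual solution for $H$.
\STATE To scan a list, add to $H$ each edge that the dual solution does not satisfy with a margin.
\WHILE{some edge that passed its earlier scans could now be violated}
\STATE Charge the two endpoints, and scan an endpoint once its charges pay for its list.
\ENDWHILE
\STATE The dual solution now certifies that $H$ contains a nearly maximum matching. Halve the error and repeat.
\end{algorithmic}}
\caption{An outline of the algorithm for maximum matching\label{alg:outline}}
\end{algorithm}

We share the idea of deferral with Ahn and Guha~\cite{AG}, who used it for approximate matching in MapReduce. They iterate on a penalty formulation of the dual, and recover the matching from the few edges that the iterations touched. Their key observation is that accesses and iterations can be counted separately: a \emph{deferred} sample remains usable as long as the multipliers stay within a promised range. Their promise comes from a worst case bound on each step, so all samples expire together. An exact algorithm runs for too long to afford that. In this paper each vertex holds its own promise, and expirations are bounded in an amortized sense.

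\medskip\noindent{\bf New Relaxations:} Our dual assigns a \emph{height} in $[0,1]$ to each vertex. It has no odd-set variables, because the odd sets are read from the Gallai--Edmonds decomposition of $H$. That decomposition can change greatly when an edge is added. We show that the optimum is nevertheless monotone, and that the changes which destroy structure take place at height zero, where our penalty ignores them.

The penalty is what permits deferral. Give each edge of $H$ a length roughly equal to its slack. At each scale $R$, a vertex $u$ pays the logarithm of a smoothed count of the vertices within distance $R$. The count defines a probability distribution, the \emph{profile} of $u$. The penalty is convex, and its curvature records both a change in the profile and a movement of $u$ relative to the vertices in it. The endpoints of an edge that passed a scan have overlapping profiles, at a scale comparable to its slack. So the edge cannot become violated unless \emph{one of its own endpoints} contributes to the increase of the optimum. A volume argument does not provide this, since it may charge a single unit for a movement that affects a large set of vertices.

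\medskip\noindent{\bf Related Work:} Quantum algorithms for matching were studied by Ambainis and \v Spalek~\cite{AS}; the recent paper~\cite{MIG} tabulates the known bounds. The closest work is that of Blikstad et al.~\cite{BBEMN}. They apply a cutting plane method to the vertex cover polytope and obtain $O(n^{3/2}\log^2n)$ quantum queries for \emph{bipartite} graphs in the adjacency \emph{matrix} model. There a pair found to be absent never has to be examined again, which has no analogue for lists. The difficulty of extending their method to odd sets is discussed in~\cite{BBEMN,CJSY}.

Several of our ingredients have earlier sources. Adding a constraint when it raises a bounded barrier is the principle of Vaidya's method~\cite{Vaidya}, and our rule for adding edges resembles the greedy spanner~\cite{ADDJS}. Weights that decay exponentially with distance are familiar from low diameter decompositions~\cite{MPX}. Counting large changes over dyadic time intervals is standard in robust interior point methods~\cite{LV}. Charging both endpoints is the weighted vertex cover rule of~\cite{BE}. The lower bound is a routine adversary argument in the manner of~\cite{DHHM}.

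\medskip\noindent{\bf Roadmap:} Section~\ref{sec:frame} gives the framework and its main theorem (Theorem~\ref{thm:frame}). Section~\ref{sec:match} applies it to matching and derives Theorem~\ref{thm:tests} from four lemmas. Section~\ref{sec:quantum} proves Theorem~\ref{thm:quantum}. Sections~\ref{sec:edge}--\ref{sec:pairs} prove the three lemmas that remain.

\section{Dual-Primal Algorithms with Deferred Scans}\label{sec:frame}

\subsection{The Framework}

All graphs have vertex set $V$, and $\nu(H)$ is the size of a maximum matching of $H$. Let $L=\lceil\log_2n\rceil$ and $Q=4L$. Fix positive integer weights $w_v$ with sum $W$. The weight $w_v$ will be the price of scanning $v$.

\begin{definition}\label{def:rule}
A {\bf dual rule} assigns a number $\Phi(H)$ to each graph $H$, and declares each pair of vertices {\bf safe} or {\bf unsafe} for $H$. Every edge of $H$ must be safe for $H$. Some of the unsafe pairs are declared {\bf violated}.

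The rule is {\bf $(\Gamma,\eps)$-deferrable} for $H_0\subseteq G$ if the following holds for every chain $H_0\subset H_1\subset\dots\subset H_T\subseteq G$ that adds one edge at a time. There are {\bf drifts} $\delta_u(a,b)\ge0$, for $u\in V$ and $0\le a<b\le T$, that satisfy the conditions below. We call $u$ {\bf calm} on $[a,b]$ if $\delta_u(a,b)\le\eps$.
\begin{enumerate}[(d1)]
\item {\sc (Range.)} $\Phi(H_T)-\Phi(H_0)\le\Gamma$.
\item {\sc (Budget.)} $\sum_uw_u\delta_u(a,b)\le\Phi(H_b)-\Phi(H_a)$.
\item {\sc (Progress.)} If the edge added to $H_t$ is unsafe for $H_t$ and $\nu(H_{t+1})=\nu(H_t)$, then one of its endpoints is not calm on $[t,t+1]$.
\item {\sc (Deferral.)} Suppose a pair is safe for $H_a$ and violated for $H_b$, and $[a,b]$ is divided at integer points into at most $Q$ intervals. Then on one of these intervals, one of the two vertices is not calm.
\end{enumerate}
\end{definition}

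\begin{theorem}\label{thm:frame}
Given a $(\Gamma,\eps)$-deferrable rule for $H_0\subseteq G$, Algorithm~\ref{alg:main} ends with a graph $H\subseteq G$ for which no edge of $G$ is violated. It makes at most $\Gamma/\eps+n/2$ positive tests. If $v$ is scanned $s_v$ times, then $\sum_vw_vs_v\le W+4L\Gamma/\eps$.
\end{theorem}

The \emph{time} is the number of edges added so far, and $H_t$ is the graph at time $t$. A scan occupies all times from its start to its end, inclusive. A pair is \emph{suspicious} if it is violated now and, for each of its two vertices, the pair was safe at some time during the latest scan of that vertex. The algorithm can decide this for every pair without access to $G$.

\begin{algorithm}[h]
{\small
\begin{algorithmic}[1]
\STATE To \emph{scan} $v$, go through its list in order. For each entry, test whether it forms an unsafe pair with $v$ for the current $H$, and if so add that edge to $H$. At the end set the credit $c_v$ to $0$.
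\STATE Start with $H=H_0$ and scan every vertex.
\WHILE{there is a suspicious pair}
\STATE Take the first such pair $\{u,v\}$ in a fixed order, and increase $c_u$ and $c_v$ by one.
\STATE Scan $u$ if $c_u=w_u$. Scan $v$ if $c_v=w_v$.
\ENDWHILE
\end{algorithmic}}
\caption{The algorithm for Theorem~\ref{thm:frame}\label{alg:main}}
\end{algorithm}

\subsection{Proof of Main Theorem}

Each positive test adds a new edge, since the edges of $H$ are safe. So the last time $T$ is less than $2^{2L}$. By (d2), $\Phi(H_t)$ never decreases. At most $n/2$ additions increase $\nu$, and by (d2) and (d3) every other addition increases $\Phi$ by more than $\eps$. With (d1), this bounds the positive tests.

Just after an entry is processed, its edge is safe: either the test was negative, or the edge now belongs to $H$. So every edge of $G$ is safe at some time during each scan of either endpoint. A violated edge of $G$ is therefore suspicious, and none remains when the loop ends.

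It remains to count the iterations of the loop. Call $[i2^j,(i+1)2^j]\subseteq[0,T]$ a dyadic interval. These have at most $2L$ different lengths, and any interval of $[0,T]$ with integer endpoints can be divided into at most $4L=Q$ of them. Consider an iteration at time $b$ with the pair $\{u,v\}$. Let $a$ be the later of the two safe times in the definition of a suspicious pair. Then $a<b$, and the latest scans of $u$ and $v$ both started no later than $a$. By (d4) there are $x\in\{u,v\}$ and a dyadic interval $I\subseteq[a,b]$ on which $x$ is not calm. Charge the iteration to $(x,I)$.

No scan of $x$ separates two iterations charged to the same $(x,I)$. Such a scan would start no earlier than the right end of $I$, because of the first iteration, and no later than the left end of $I$, because of the second. Each of these iterations increases $c_x$, so there are at most $w_x$ of them. By (d1) and (d2), the number of iterations is at most
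\[
\sum_{I}\ \sum_{x:\,\delta_x(I)>\eps}w_x\ \le\ \frac1\eps\sum_I\sum_xw_x\delta_x(I)\ \le\ \frac{2L\Gamma}{\eps}.
\]
Each iteration creates two credits, and each scan of $v$ after the first uses up $w_v$ credits. The theorem follows. \qed

\section{Nonbipartite Matching}\label{sec:match}

Let $\df(H)=n-2\nu(H)$. Let $D(H)$ be the set of vertices missed by some maximum matching of $H$, let $A(H)$ be the set of their neighbors outside $D(H)$, and let $C(H)$ be the rest. A \emph{component} will always mean a connected component of $H[D(H)]$.

We use the Gallai--Edmonds theorem~\cite[Theorem 3.2.1]{LP}. It states that deleting any one vertex from a component leaves a graph with a perfect matching, so components have odd size. Moreover, every maximum matching matches $C(H)$ within itself, matches all but one vertex of each component within that component, and matches the vertices of $A(H)$ into distinct components. Hence $\df(H)$ is the number of components minus $|A(H)|$. We also use the following elementary bound. If deleting a set $Y$ from a graph leaves $k$ odd connected pieces, then its deficiency is at least $k-|Y|$.

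\begin{definition}
The {\bf height polytope} of $H$ is
\[
P(H)=\{h\in[0,1]^V:\ h=0\text{ on }C(H),\ \ h_v\ge h_u\text{ for every edge $uv$ of $H$ with }u\in D(H)\}.
\]
Such an $h$ has a constant value $h_X$ on each component $X$. Let $\ell_H(h)=\sum_Xh_X-\sum_{v\in A(H)}h_v$.
\end{definition}

For any maximum matching $M$ of $H$ and any $h\in P(H)$, the Gallai--Edmonds theorem gives
\begin{equation}\label{eq:ell}
\ell_H(h)=\sum_{v\text{ missed by }M}h_v-\sum_{xy\in M}|h_x-h_y|\ \le\ \df(H).
\end{equation}
The indicator vector of $D(H)\cup A(H)$ attains this bound. The first lemma compares the polytopes before and after an edge is added.

\begin{lemma}[Proved in Section~\ref{sec:edge}]\label{lem:edge}
Let $H'$ be $H$ with one more edge.
\begin{enumerate}[(a)]
\item Each component of $H$ lies inside a component of $H'$ or inside $C(H')$. The second case is possible only if $\nu(H')>\nu(H)$.
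\item A vertex of $A(H)\cap D(H')$ lies in a component of $H'$ with at least two vertices.
\item If $h'\in P(H')$, and $h$ is $h'$ with the coordinates in $C(H)$ set to zero, then $h\in P(H)$ and $\ell_H(h)\ge\ell_{H'}(h')$.
\end{enumerate}
\end{lemma}

\medskip\noindent{\bf Parameters:} Set
\[
\eta=\frac1{8n},\quad K=16Q,\quad \kappa=\frac1{128Q^2},\quad \eps=\frac{1}{2^{33}Q^{7}},\quad \sigma=\sqrt{2\eps}=\frac1{2^{16}Q^{7/2}},\quad \Rmax=\frac1{32Q}.
\]
The \emph{scales} are the numbers $\Rmax/2^j$ for $0\le j\le L+1$. The smallest scale satisfies $\Rmin\le\eta/(8Q)$. By adding isolated vertices we may assume that $n$ exceeds an absolute constant, so that $\eta\le\Rmax$ and $ne^{-Q}\le\eps/2$.

\medskip\noindent{\bf Distances and Profiles:} Fix $H$ and $h\in P(H)$. An edge of $H$ is \emph{live} if it has an endpoint in $D(H)$. A live edge inside a component has length $0$. A live edge $uv$ with $u\in D(H)$ and $v\in A(H)$ has length $h_v-h_u+\eta$. Let $d(u,v)$ be the shortest path distance over live edges, possibly infinite. Then $|h_u-h_v|\le d(u,v)$, and $d(u,v)\ge\eta$ for distinct vertices that do not share a component. Since lengths are affine in $h$, each finite distance is a concave function on $P(H)$.

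Let $\phi(z)=(\sqrt{1+z^2}-1)/2$. This function is $\frac12$-Lipschitz, with $\phi(0)=0$ and $\phi''(z)=\frac12(1+z^2)^{-3/2}$. For a vertex $u$ and a scale $R$, define
\[
q_{u,R}(x)=\max\Big\{-Q,\ -\frac{d(u,x)}R+\phi\Big(\frac{h_x-h_u}R\Big)\Big\},\qquad
Z_{u,R}=\sum_{x\in V}e^{q_{u,R}(x)},\qquad
\pi_{u,R}(x)=\frac{e^{q_{u,R}(x)}}{Z_{u,R}}.
\]
The distribution $\pi_{u,R}$ is the \emph{profile} of $u$ at scale $R$. The second term in the maximum is at most $-d(u,x)/(2R)$, and $q_{u,R}(u)=0$. So $1\le Z_{u,R}\le n$. Call $x$ \emph{near} $u$ at scale $R$ if $q_{u,R}(x)>-Q$. Then
\begin{equation}\label{eq:near}
|h_x-h_u|\le d(u,x)<2QR\le\tfrac1{16}\qquad\text{for $x$ near $u$}.
\end{equation}
Every other vertex has mass at most $e^{-Q}$ in the profile, for a total of at most $\eps/2$.

\medskip\noindent{\bf The Penalized Dual:} Let $\Lambda=16(L+2)\ln n$, so that $0\le\sum_R\ln Z_{u,R}\le\Lambda/16$. The penalty of $u$ is
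\[
\Psi^H_u(h)=h_u^2+U^H_u(h),\qquad U^H_u(h)=\max\Big\{0,\ \sum_R\ln Z_{u,R}+\Lambda\big(h_u-\tfrac18\big)\Big\}.
\]
The functions $q_{u,R}(x)$, $\ln Z_{u,R}$ and $U^H_u$ are all convex on $P(H)$, and $0\le\Psi^H_u\le\Lambda+1$. If $h_u\le\frac1{16}$ then $U^H_u=0$. If $h_u\ge\frac18$ then $U^H_u$ equals the second term of its maximum.

Let $B=(\Lambda+1)W$. Given an error parameter $\Delta\ge1$, set $\lambda=8B/\Delta$ and
\begin{equation}\label{eq:program}
\Phi(H)=\min_{h\in P(H)}F_H(h),\qquad F_H(h)=-\lambda\,\ell_H(h)+\sum_uw_u\Psi^H_u(h).
\end{equation}
The function $F_H$ is continuous and strictly convex, so the minimizer is unique. Unless another point is named, heights, distances and profiles refer to this minimizer. Write $\bar d=\min\{d,\Rmax\}$.

\begin{definition}\label{def:safe}
Consider an ordering $(u,v)$ of a pair such that $u\in D(H)$ and $v$ is outside the component of $u$. The pair is {\bf unsafe} if, for some such ordering,
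\[
h_u\ge\tfrac38\quad\text{and}\quad\big[\ v\notin A(H)\ \text{ or }\ h_v-h_u+\eta<\bar d(u,v)/K\ \big].
\]
It is {\bf violated} if, for some such ordering,
\[
h_u\ge\tfrac12\quad\text{and}\quad\big[\ v\notin A(H)\ \text{ or }\ h_v-h_u+\eta\le0\ \big].
\]
\end{definition}

Violated pairs are unsafe because $\bar d(u,v)\ge\eta>0$. An edge $uv$ of $H$ that leaves the component of $u$ has $v\in A(H)$ and $h_v-h_u+\eta\ge d(u,v)$. So the edges of $H$ are safe, and we have a dual rule.

\begin{lemma}[Proved in Section~\ref{sec:cert}]\label{lem:cert}
For every $H$ we have $0\le\Phi(H)+\lambda\df(H)\le B$. If $H\subseteq G$ and no edge of $G$ is violated for $H$, then $\df(H)-\df(G)\le\Delta/2$.
\end{lemma}

For a chain $H_0\subset\dots\subset H_T$ as in Definition~\ref{def:rule}, a superscript $t$ refers to $H_t$ and its minimizer $h^t$. We write $\|\cdot\|$ for total variation distance.

\begin{lemma}[Proved in Section~\ref{sec:drift}]\label{lem:drift}
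There are drifts $\delta_u(a,b)\ge0$ that satisfy (d2) and have the following properties. If $u$ is calm on $[a,b]$, then $|h^b_u-h^a_u|\le\sigma$. If in addition $h^a_u\ge\frac14$, then:
\begin{enumerate}[(i)]
\item $\|\pi^a_{u,R}-\pi^b_{u,R}\|\le\sigma$ for every scale $R$.
\item For every scale $R$, the vertices $x$ with $|(h^b_x-h^b_u)-(h^a_x-h^a_u)|\ge\kappa R$ have total mass at most $\frac1{100}$ in $\pi^a_{u,R}$.
\item $u\notin C(H_t)$ for all $a\le t\le b$, and if $u\in A(H_a)$ then $u\in A(H_b)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Proved in Section~\ref{sec:pairs}]\label{lem:pairs}
These drifts satisfy (d3) and (d4).
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tests}]
Let $D_0=1+2m/n$ and $w_v=1+\lfloor\deg(v)/D_0\rfloor$. Then $W\le2n$ and $\deg(v)\le D_0w_v$. Start with the empty graph $H$. Run Algorithm~\ref{alg:main} once for each of $\Delta=2^L,2^{L-1},\dots,1$, starting each phase from the graph left by the previous one.

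By Lemma~\ref{lem:cert} and induction, each phase starts with $\df(H)-\df(G)\le\Delta$. The same lemma then gives (d1) with $\Gamma=\lambda\Delta+B=9B$. By Lemmas~\ref{lem:drift} and~\ref{lem:pairs} the rule is $(9B,\eps)$-deferrable, and $9B/\eps=O(nL^9)$. By Theorem~\ref{thm:frame}, a phase makes $O(nL^9)$ positive tests, and at most $D_0\sum_vw_vs_v=O((m+n)L^{10})$ tests in all.

After the last phase $\df(H)-\df(G)\le\frac12$. So a maximum matching of $H$ is a maximum matching of $G$.
\end{proof}

\subsection{The Dual Certificate: Lemma~\ref{lem:cert}}\label{sec:cert}

The penalties in \eqref{eq:program} sum to a number in $[0,B]$, and the maximum of $\ell_H$ is $\df(H)$. This proves the first statement. It also shows that the minimizer satisfies
\[
\ell_H(h)\ge-\Phi(H)/\lambda\ge\df(H)-\Delta/8.
\]
Let $\X_\theta$ be the set of components of height at least $\theta$, and let $A_\theta=\{v\in A(H):h_v\ge\theta\}$. Then $\ell_H(h)=\int_0^1(|\X_\theta|-|A_\theta|)\,d\theta$.

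Deleting $A_\theta$ from $H$ isolates each member of $\X_\theta$, so the integrand is at most $\df(H)$. For $\theta\ge\frac12$, deleting $A_{\theta-\eta}$ from $G$ isolates each member of $\X_\theta$, because no edge of $G$ is violated. So $|\X_\theta|-|A_{\theta-\eta}|\le\df(G)$ in this range. Finally, $\int_{1/2}^1(|A_{\theta-\eta}|-|A_\theta|)\,d\theta\le n\eta=\frac18$. Therefore
\[
\df(H)-\frac\Delta8\ \le\ \ell_H(h)\ \le\ \frac{\df(H)+\df(G)}2+\frac18,
\]
and $\df(H)-\df(G)\le(\Delta+1)/4\le\Delta/2$. \qed

\section{Quantum Queries to Adjacency Lists}\label{sec:quantum}

We prove Theorem~\ref{thm:quantum}.

\medskip\noindent{\bf The Upper Bound.} We use the following result.

\begin{theorem}[Lin and Lin~\cite{LL}]\label{thm:LL}
Let $f$ be a function on a subset of $\{0,1\}^N$, with any range. Suppose a classical algorithm computes $f$ with at most $T$ queries. Suppose it also guesses each answer before the query, and makes at most $P$ wrong guesses on any input. Then $f$ has bounded-error quantum query complexity $O(\sqrt{TP})$.
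\end{theorem}

Encode the lists as a bit string with one bit for each test $(v,i,S)$. A quantum query to this string can be simulated with two queries to the lists. Let $f$ be the matching returned by the algorithm of Theorem~\ref{thm:tests}. A test is one bit query, and after a positive test $L$ more bit queries identify the neighbor. Always guess that the answer is $0$. Then $T=O((m+n)L^{11})$ and $P=O(nL^{11})$, and Theorem~\ref{thm:LL} gives the upper bound.

\medskip\noindent{\bf The Lower Bound.} Let $k$ be the largest odd integer that is at most $n/6$. Let $r=\min\{k,\lfloor m/(2k)\rfloor\}-1$, so that $r=\Theta(m/n)$. Consider a $0/1$ matrix $z$ with rows $i\in\mathbb Z_k$, columns $p\in\{1,\dots,r\}$, and at most one $1$ in each row.

Take vertices $u_i,v_i,x_i,y_i$ for $i\in\mathbb Z_k$, and give each $x_i$ and each $y_i$ a private neighbor of degree one. For each $(i,p)$, add the edges
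\[
u_ix_{i+p},\ \ v_iy_{i-p}\quad\text{if }z_{i,p}=0,\qquad\qquad u_iv_i,\ \ x_{i+p}y_{i-p}\quad\text{if }z_{i,p}=1.
\]
These edges occupy position $p$ in the lists of their four endpoints, and the private neighbors come last. The graph is simple, because $(i+p,i-p)$ determines $(i,p)$. It is bipartite, with the $u_i$ and $y_i$ on one side and the $v_i$ and $x_i$ on the other. It has $6k\le n$ vertices and $2k(r+1)\le m$ edges. Its degrees do not depend on $z$, and each list entry depends on at most one bit of $z$.

The vertices $x_i,y_i$ cover all edges except those of the form $u_iv_i$, and they can be matched to their private neighbors. So the maximum matching has size $2k+|z|$, where $|z|$ is the number of ones.

Ambainis~\cite{Amb} proved the following. Suppose each input in a set $X$ has at least $\mu$ Hamming neighbors in a set $Y$, and each input in $Y$ has at least $\mu'$ Hamming neighbors in $X$. Then distinguishing $X$ from $Y$ takes $\Omega(\sqrt{\mu\mu'})$ quantum queries. Let $X$ and $Y$ be our matrices with $|z|=(k-1)/2$ and $|z|=(k+1)/2$. Then $\mu=r(k+1)/2$ and $\mu'=(k+1)/2$, and the bound is $\Omega(k\sqrt r)=\Omega(\sqrt{mn})$. \qed

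\section{Proof of Lemma~\ref{lem:edge}}\label{sec:edge}

Write $D,A,C$ for the decomposition of $H$, and $D',A',C'$ for that of $H'$.

\medskip\noindent{\bf The matching number is unchanged.} Every maximum matching of $H$ is maximum in $H'$, so $D\subseteq D'$. This gives (a). It also gives (b), since a vertex of $A$ has a neighbor in $D$.

For (c), consider an edge $uv$ of $H$ with $u\in D$. Neither endpoint is in $C$, and $u\in D'$, so $h_v=h'_v\ge h'_u=h_u$. Thus $h\in P(H)$. Now apply \eqref{eq:ell} to both graphs with the same maximum matching $M$ of $H$. This matching covers $C$ and matches it within itself. So setting the heights in $C$ to zero only removes nonpositive terms, and $\ell_H(h)\ge\ell_{H'}(h')$.

\medskip\noindent{\bf The matching number increases.} Let $xy$ be the new edge. The maximum matchings of $H'$ are exactly the sets $M\cup\{xy\}$, where $M$ is a maximum matching of $H$ that misses $x$ and $y$.

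Let $z\in D'$. Then some such $M$ also misses $z$, so $x,y,z$ lie in three different components of $H$. No edge of $M$ leaves the component of $z$, and we can rematch that component to miss any one of its vertices. So the whole component lies in $D'$.

It follows that $D'$ is a union of components of $H$ and contains neither $x$ nor $y$. These components are therefore the components of $H'$, and $A'\subseteq A$. The remaining components of $H$ avoid $D'\cup A'$, so they lie in $C'$. This gives (a), and (b) is vacuous.

For (c), note that $h'$ vanishes outside $D'\cup A'\subseteq D\cup A$, so $h=h'$. For an edge $uv$ of $H$ with $u\in D$, either $u\in D'$ or $h_u=0$, and in both cases $h_v\ge h_u$. Finally $\ell_H(h)=\ell_{H'}(h)$, since the additional terms of $\ell_H$ are zero. \qed

\section{Proof of Lemma~\ref{lem:drift}}\label{sec:drift}

Fix $a<b$. We first move $h^b$ into the polytope of $H_a$. Let $N=\bigcup_{a\le t<b}C(H_t)$, and let $\tilde h$ be $h^b$ with the coordinates in $N$ set to zero. Applying Lemma~\ref{lem:edge}(c) for $t=b-1,\dots,a$ gives
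\begin{equation}\label{eq:back}
\tilde h\in P(H_a),\qquad \ell_{H_a}(\tilde h)\ge\ell_{H_b}(h^b).
\end{equation}
A tilde marks a quantity computed in $H_a$ at the point $\tilde h$.

\begin{claim}\label{cl:dom}
If $\tilde h_u>\frac1{16}$, then $\tilde q_{u,R}(x)\le q^b_{u,R}(x)$ for all $R$ and $x$. Consequently $U^{H_a}_u(\tilde h)\le U^{H_b}_u(h^b)$ for every $u$.
\end{claim}
\begin{proof}
We may assume $\tilde q_{u,R}(x)>-Q$. By \eqref{eq:near}, a shortest live path from $u$ to $x$ in $H_a$ has length less than $\frac1{16}$. So every vertex $y$ on it has $\tilde h_y>0$. Hence $\tilde h_y=h^b_y$, and $y\notin C(H_t)$ for all $a\le t\le b$.

By Lemma~\ref{lem:edge}(a), the vertices of the path that are in $D(H_a)$ are also in $D(H_b)$. So every edge of the path is live in $H_b$, and its length there is either unchanged or zero. Thus $d^b(u,x)\le\tilde d(u,x)$. The argument of $\phi$ is the same on both sides, which proves the first statement.

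The second statement follows if $\tilde h_u>\frac1{16}$, because then $\tilde h_u=h^b_u$. Otherwise its left side is zero.
\end{proof}

\noindent{\bf The drifts.} Let $\hat h=(h^a+\tilde h)/2\in P(H_a)$. A hat marks a quantity computed in $H_a$ at this point. Define
\[
\delta_u(a,b)=\Psi^{H_a}_u(h^a)+\Psi^{H_b}_u(h^b)-2\Psi^{H_a}_u(\hat h).
\]
We have $F_{H_a}(\hat h)\ge\Phi(H_a)$, and $\ell_{H_a}$ is linear. Together with \eqref{eq:back}, this gives
\[
\sum_uw_u\delta_u(a,b)=\Phi(H_a)+\Phi(H_b)-2F_{H_a}(\hat h)+\lambda\big(\ell_{H_b}(h^b)-\ell_{H_a}(\tilde h)\big)\le\Phi(H_b)-\Phi(H_a),
\]
which is (d2).

By convexity and Claim~\ref{cl:dom}, the terms $U_u$ contribute a nonnegative amount to $\delta_u$. The squares contribute $\frac12(h^a_u-h^b_u)^2$ if $u\notin N$, and $\frac12(h^a_u)^2+(h^b_u)^2$ if $u\in N$. In both cases $\delta_u\ge\frac12(h^a_u-h^b_u)^2\ge0$. So a calm vertex has $|h^b_u-h^a_u|\le\sigma$.

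From now on $u$ is calm and $h^a_u\ge\frac14$. Then $u\notin N$, as otherwise $\delta_u\ge\frac1{32}$. So $h^a_u$, $\hat h_u$ and $\tilde h_u=h^b_u$ are all at least $\frac18$. At these three points $U_u$ equals the second term of its maximum, and the linear parts cancel in $\delta_u$. What remains is the sum over all scales of
\[
\ln Z^a_{u,R}+\ln Z^b_{u,R}-2\ln\hat Z_{u,R}.
\]
Each summand is nonnegative, by convexity and Claim~\ref{cl:dom}, so each is at most $\eps$.

Fix a scale $R$ and drop the subscripts $u,R$. For each vertex $x$ let
\[
z_x=\frac{h^a_x-h^a_u}R,\qquad \tilde z_x=\frac{\tilde h_x-\tilde h_u}R,\qquad \gamma_x=\frac{\phi(z_x)+\phi(\tilde z_x)}2-\phi\Big(\frac{z_x+\tilde z_x}2\Big)\ge0.
\]
Distances are concave and $\tilde q\le q^b$, so $\hat q(x)\le\max\{-Q,\ \frac12(q^a(x)+q^b(x))-\gamma_x\}$. Sum the exponentials and divide by $\sqrt{Z^aZ^b}\ge1$. We obtain
\[
e^{-\eps/2}\le\frac{\hat Z}{\sqrt{Z^aZ^b}}\le ne^{-Q}+\sum_x\sqrt{\pi^a(x)\pi^b(x)}\,e^{-\gamma_x},
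\]
and therefore
\begin{equation}\label{eq:bhat}
\sum_x\sqrt{\pi^a(x)\pi^b(x)}\,e^{-\gamma_x}\ge1-\eps.
\end{equation}

\medskip\noindent{\bf Part (i).} By \eqref{eq:bhat}, $\sum_x\big(\sqrt{\pi^a(x)}-\sqrt{\pi^b(x)}\big)^2\le2\eps$. The Cauchy--Schwarz inequality then gives $\|\pi^a-\pi^b\|\le\sqrt{2\eps}=\sigma$.

\medskip\noindent{\bf Part (ii).} Let $Y$ be the set of vertices $x$ that are near $u$ at time $a$ and have $|\tilde z_x-z_x|\ge\kappa$. For these $x$ we have $|z_x|<2Q$ by \eqref{eq:near}. On $[-2Q-1,2Q+1]$ we have $\phi''\ge1/(54Q^3)$. Since $\phi$ is convex, $\gamma_x$ does not decrease as $\tilde z_x$ moves away from $z_x$. Evaluating it at distance $\kappa$ gives
\[
\gamma_x\ge\frac{\kappa^2}{8\cdot54Q^3}\ge2^{10}\eps,\qquad\text{and so}\qquad 1-e^{-\gamma_x}\ge2^9\eps\qquad(x\in Y).
\]
Since $\sum_x\sqrt{\pi^a(x)\pi^b(x)}\le1$, inequality \eqref{eq:bhat} implies $\sum_{x\in Y}\sqrt{\pi^a(x)\pi^b(x)}\le2^{-9}$. Hence
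\[
\pi^a(Y)\le\sum_{x\in Y}\min\{\pi^a(x),\pi^b(x)\}+\|\pi^a-\pi^b\|\le2^{-9}+\sigma.
\]
Now let $x\notin Y$ be near $u$ at time $a$. Then $|\tilde h_x-\tilde h_u|\le(2Q+1)R\le\frac3{32}<\tilde h_u$. So $\tilde h_x$ is positive and equals $h^b_x$, and therefore $|(h^b_x-h^b_u)-(h^a_x-h^a_u)|<\kappa R$. The exceptional vertices thus have mass at most $2^{-9}+\sigma+\eps/2<\frac1{100}$.

\medskip\noindent{\bf Part (iii).} We have seen that $u\notin N$ and $h^b_u>0$, so $u$ is never in $C(H_t)$. Suppose $u\in A(H_a)$ and $u\in D(H_b)$, and consider the scale $\Rmin$.

At time $a$, every other vertex is at distance at least $\eta\ge2Q\Rmin$ from $u$. None of them is near $u$, so $\pi^a(u)\ge1-\eps/2$.

At some step, $u$ moved from $A(H_t)$ to $D(H_{t+1})$. By Lemma~\ref{lem:edge}(b) and (a), the component of $u$ in $H_b$ contains a second vertex $x$. Then $q^b(x)=q^b(u)=0$, so $\pi^b(u)\le\frac12$. This contradicts (i). \qed

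\section{Proof of Lemma~\ref{lem:pairs}}\label{sec:pairs}

The \emph{overlap} of $u$ and $v$ at scale $R$ is $\sum_x\min\{\pi_{u,R}(x),\pi_{v,R}(x)\}=1-\|\pi_{u,R}-\pi_{v,R}\|$. By Lemma~\ref{lem:drift}(i), it changes by at most $2\sigma$ over an interval on which both vertices are calm and start at height at least $\frac14$.

\begin{claim}\label{cl:overlap}
If $d(u,v)\le R$, the overlap at scale $R$ exceeds $\frac1{21}$. If $d(u,v)\ge4QR$, it is at most $\eps/2$.
\end{claim}
\begin{proof}
In the first case $|h_u-h_v|\le R$, and $\phi$ is $\frac12$-Lipschitz, so $|q_{u,R}(x)-q_{v,R}(x)|\le\frac32$ for every $x$. Hence $\pi_{u,R}\ge e^{-3}\pi_{v,R}$ pointwise, and $e^{-3}>\frac1{21}$. In the second case \eqref{eq:near} shows that no vertex is near both $u$ and $v$. So each term of the overlap is at most $e^{-Q}$.
\end{proof}

\begin{claim}\label{cl:rigid}
Let $[a,b]$ be divided into at most $Q$ intervals, with $u$ and $v$ calm on each. Suppose $h^a_u,h^a_v\ge\frac13$ and $d^a(u,v)\ge\eta$. Then
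\[
\big|(h^b_v-h^b_u)-(h^a_v-h^a_u)\big|<\bar d^{\,a}(u,v)/K.
\]
\end{claim}
\begin{proof}
At every point of the division both heights are at least $\frac13-Q\sigma\ge\frac14$, so all of Lemma~\ref{lem:drift} applies on each interval. Write $d=d^a(u,v)$. If $d\ge\Rmax$, the change is at most $2Q\sigma<\Rmax/K$.

Otherwise let $R$ be the smallest scale that is at least $d$. Since $d\ge\eta>\Rmin$, we have $R<2d$. By Claim~\ref{cl:overlap}, the overlap at scale $R$ exceeds $\frac1{21}-2Q\sigma>\frac1{50}$ at the start of each interval. The two exceptional sets of Lemma~\ref{lem:drift}(ii) account for at most $\frac1{50}$ of the overlap. So for each interval some vertex $x$ is exceptional for neither $u$ nor $v$.

Both $h_x-h_u$ and $h_x-h_v$ change by less than $\kappa R$ over that interval, so $h_v-h_u$ changes by less than $2\kappa R$. The total change is less than $2Q\kappa R<4Q\kappa d=d/(2K)$.
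\end{proof}

\noindent{\bf Condition (d3).} Suppose the edge added to $H_t$ is unsafe through the ordering $(u,v)$, the matching number does not change, and both endpoints are calm on $[t,t+1]$.

By Lemma~\ref{lem:edge}(a), $u\in D(H_{t+1})$. So the new edge is live and $h^{t+1}_v\ge h^{t+1}_u$. It follows that $h^t_v\ge\frac38-2\sigma\ge\frac13$, and in particular $v\notin C(H_t)$. Let $\bar d=\bar d^{\,t}(u,v)\ge\eta$.

If $v\in D(H_t)$, the new edge lies inside a component of $H_{t+1}$, and $d^{t+1}(u,v)=0$. If $v\in A(H_t)$, then Claim~\ref{cl:rigid} and Definition~\ref{def:safe} give
\[
d^{t+1}(u,v)\le h^{t+1}_v-h^{t+1}_u+\eta<(h^t_v-h^t_u+\eta)+\frac{\bar d}K<\frac{2\bar d}K.
\]
In both cases $d^{t+1}(u,v)<\bar d/(8Q)$.

Since $\Rmin\le\bar d/(8Q)\le\Rmax$, there is a scale $R$ with $\bar d/(8Q)\le R\le\bar d/(4Q)$. By Claim~\ref{cl:overlap}, the overlap at this scale is at most $\eps/2$ at time $t$ and more than $\frac1{21}$ at time $t+1$. But it changes by at most $2\sigma$, a contradiction.

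\medskip\noindent{\bf Condition (d4).} Suppose a pair is safe for $H_a$, and violated for $H_b$ through the ordering $(u,v)$. Suppose both vertices are calm on every interval of the division.

Since $h^b_u\ge\frac12$, the height of $u$ is at least $\frac12-Q\sigma\ge\frac38+\eta$ at every point of the division. By Lemma~\ref{lem:drift}(iii), $u$ is never in $C(H_t)$ for $a\le t\le b$. It is not in $A(H_a)$ either, because $u\in D(H_b)$. So $u\in D(H_a)$.

If $v$ shared the component of $u$ in $H_a$, then by Lemma~\ref{lem:edge}(a) it would do so in $H_b$, and the pair would not be violated. So safety for $H_a$ means that $v\in A(H_a)$ and
\[
h^a_v-h^a_u+\eta\ge\bar d^{\,a}(u,v)/K.
\]
In particular $h^a_v\ge\frac38$, so the height of $v$ is at least $\frac14$ at every point of the division. Lemma~\ref{lem:drift}(iii) gives $v\in A(H_b)$, and Claim~\ref{cl:rigid} gives $h^b_v-h^b_u+\eta>0$. So the ordering $(u,v)$ is not a violation, a contradiction.

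This proves Lemma~\ref{lem:pairs}, and with it Theorems~\ref{thm:quantum} and~\ref{thm:tests}. \qed

\end{document}
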